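\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hN}{\hat N}
\newcommand{\hmu}{\hat\mu}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ecc}{ecc}

\title[Loop equations and distances in high genus]{Loop equations and the diameter of random triangulations of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Budzinski, Chapuy and Louf on distances in uniform triangulations whose genus is proportional to their size $n$. For an explicit $L>0$, the typical distance is $L^{-1}\log n$ and the typical eccentricity is $2L^{-1}\log n$, both with tight fluctuations, and the diameter is $3L^{-1}\log n+O(\log\log n)$. The proof rests on a positive product formula, valid in every genus, for the number of triangulations with prescribed distance layers. We derive it from combinatorial loop equations with mixed boundary conditions.
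\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the graph distance in \emph{triangulations of high genus}. These are closed oriented surfaces glued from $2n$ triangles and chosen uniformly among the gluings of a prescribed genus $g$, where $g/n$ tends to some $\theta\in(0,1/2)$. Their average vertex degree exceeds six, so they are discrete models of random hyperbolic surfaces.

Their local geometry is well understood. Budzinski and Louf \cite{BL} identified the local limit, an infinite planar triangulation whose balls of radius $i$ grow like $e^{Li}$ for an explicit $L=L(\theta)$, see \cite{Bud}. On the global side, Budzinski, Chapuy and Louf \cite{BCL} proved an isoperimetric inequality. They deduced that the diameter has order $\log n$ and that the distances between most pairs of vertices differ by a bounded amount. They conjectured that the typical distance is asymptotic to $L^{-1}\log n$ and that the diameter is three times as large, the excess being due to two long planar tentacles.

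We prove this conjecture in a sharper form. We locate the typical distance and the typical eccentricity up to $O(1)$ and the diameter up to $O(\log\log n)$, and we find the limit shape of the distance profile seen from every vertex. Lions \cite{Lions} has recently studied local limits of such triangulations with boundaries, which is the natural input for an approach to typical distances by exploration. We claim no priority for the leading term of the typical distance. Our contribution is the diameter, the eccentricity, the bounded error terms and the profile.

The method is exact enumeration. The bijection of Bouttier, Di Francesco and Guitter \cite{BDG,Ch09} turns a pointed triangulation into a one-face map colored by distances, in which a color touches only itself and its two neighbours. Maps colored along a chain are the subject of the paper \cite{DOPS} of Dunin-Barkowski, Orantin, Popolitov and Shadrin, and we take our main tool from there. They obtain the loop equations of bi-colored maps by treating one edge at a time, at the cost of a boundary of mixed color. They then show that a principal specialization turns the mixed boundary into a differential operator. We do the same with a specialization at two points of opposite signs, which selects the maps with one face. It can be iterated along a chain of any length, and it gives a product of factorials with no signs.

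Several ingredients have close relatives. The specialized loop equation is a combinatorial form of the radial calculus of $(1|1)$ supermatrices, as in \cite{Guhr}. The odd integers in our formula correspond to the odd cycles of Chapuy, F\'eray and Fusy \cite{CFF}. Product formulas for profiles of embedded trees were found by Bousquet-M\'elou and Chapuy \cite{BMC}, and Chapuy \cite{Ch10} used trees with glued vertices to describe the distance profile in fixed genus.

The product formula shows that the layers nearly solve the recursion that governs the planar two-point function \cite{BG}. The relevant solution is the known one, with the opposite sign of its integration constant. The formula is precise enough to control events of probability $1/n$, as the diameter requires.

\subsection{Organization of the paper}
Section~\ref{sec:tri} contains the definitions, the two results on high genus that we quote, and the main theorem.

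In Section~\ref{sec:col} we pass to colored maps and state the product formula.

In Section~\ref{sec:loop} we derive the loop equations and prove that formula.

In Section~\ref{sec:shape} we find the sizes of the large layers, and in Section~\ref{sec:ends} we treat the small layers at the two ends.

In Section~\ref{sec:dist} we prove the main theorem.

\section{Triangulations of high genus}\label{sec:tri}

\subsection{Definitions}
Triangulations are connected and oriented, and may have loops and multiple edges. A triangulation of genus $g$ with $2n$ triangles has $3n$ edges and $n+2-2g$ vertices. Let $\tau(n,g)$ be the number of those that are rooted at an oriented edge, and let $T_{n,g}$ be a uniform one. We write $d$ for the graph distance and $\ecc(o)=\max_x d(o,x)$.

For $L>0$ put $m=e^{-L}$, $\mu=e^{-L/2}$ and
\[
\lambda=\frac{m(1+m)}{(1+10m+m^2)^{3/2}},\qquad
\kappa=\frac{1-m}{(1+10m+m^2)^{1/2}}.
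\]
Then $d\kappa/dL=6\lambda$, and $\lambda$ decreases from $1/(12\sqrt3)$ to $0$.

\begin{definition}
For $\theta\in(0,1/2)$, the number $L(\theta)$ is the solution of
\begin{equation}\label{eq:L}
1-2\theta=\frac{6\lambda L}{\kappa}=\frac{3L\coth(L/2)}{5+\cosh L}.
\end{equation}
\end{definition}

The right side goes from $1$ to $0$. Its derivative is negative, because a comparison of Taylor coefficients gives $(5+\cosh L)\sinh L<L(5+\cosh L+\sinh^2L)$. So $L(\theta)$ is well defined and analytic.

In asymptotic statements, $(n,g)$ runs through a sequence with $n\to\infty$ and $g/n\to\theta\in(0,1/2)$. The quantities $L,m,\mu,\lambda,\kappa$ are evaluated at $g/n$, and
\[
\ell=\frac{\log n}{L},\qquad N=\frac{6\lambda n}{\kappa}.
\]
The letters $c,C$ denote positive constants independent of $n$, and $\asymp$ means equality up to such factors. ``With high probability'' means with probability tending to $1$.

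\subsection{Known results}

\begin{theorem}[\cite{BL}]\label{thm:BL}
Uniformly for $g/n$ in compact subsets of $(0,1/2)$, we have $\log\tau(n,g)=\Psi(n,g)+o(n)$, where
\[
\Psi(n,g)=2g\log\frac{12g}{e}-\int_{2g}^n\log\lambda\big(L(g/n')\big)\,dn'.
\]
\end{theorem}

In \cite{BL} the parameter $\lambda$ is written as $h/(1+8h)^{3/2}$, with $h=m/(1+m)^2$ in our notation. We need only the consequence
\begin{equation}\label{eq:dPsi}
d\Psi=-\log\lambda\,dn+2\log N\,dg.
\end{equation}
To see it, note that \eqref{eq:L} and $d\kappa=6\lambda\,dL$ give $2\,d\theta=2\theta\,d\log(\lambda/\kappa)-d\log\lambda$. Hence $2g\log(N/e)-n\log\lambda$ has the differential \eqref{eq:dPsi}. It tends to $2g\log(12g/e)$ as $n\downarrow2g$, so it equals $\Psi$.

\begin{theorem}[\cite{BCL}]\label{thm:BCL}
With high probability, every set of $k\le n$ triangles of $T_{n,g}$ shares at least $ck/\log n$ edges with its complement.
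\end{theorem}

The inequality of \cite{BCL} gives $ck$ edges when the set and its complement are connected and $k\ge C\log n$. The form above follows, since a sparsest cut of a connected graph can be chosen with both sides connected.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $g/n\to\theta\in(0,1/2)$, and let $x,y$ be independent uniform vertices of $T_{n,g}$.
\begin{enumerate}
\item The random variables $d(x,y)-\ell$ and $\ecc(x)-2\ell$ are tight.
\item With high probability, $|\diam T_{n,g}-3\ell|\le C\log\log n$.
\item With high probability, for every vertex $o$ there is $\xi>0$ such that the proportion of vertices at distance more than $i$ from $o$ is
\[
\frac1L\log\frac{1+\xi m^{i}}{1+\xi m^{i+1}}+o(1),
\]
uniformly in $o$ and $i\ge0$.
\end{enumerate}
In particular, $d(x,y)/\log n\to1/L(\theta)$ and $\diam T_{n,g}/\log n\to3/L(\theta)$ in probability.
\end{theorem}

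\section{Distances and colored maps}\label{sec:col}

\subsection{Pointed triangulations and mobiles}
Unrooted objects are counted with the inverse order of their automorphism group. The number of triangulations with a marked vertex $o$ is then
\[
Z(n,g)=\frac{n+2-2g}{6n}\,\tau(n,g).
\]
We assume that there are at least two vertices.

The \emph{height} of a vertex is its distance to $o$. An edge or a triangle is \emph{flat} if all its vertices have the same height. A triangle that is not flat has one flat side and, in clockwise order, one descending side. We draw a new map whose nodes are colored by integers, called \emph{sites}:
\begin{itemize}
\item a vertex of height $i\ge1$ is a node at site $2i$;
\item the midpoint of a flat edge of height $i$ is a node at site $2i+1$;
\item the center of a flat triangle of height $i$ is a node at site $2i+1$, joined to the midpoints of its three sides;
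\item in every other triangle, a \emph{link} joins the midpoint of the flat side to the corner where the descending side starts.
\end{itemize}

\begin{definition}
A \emph{mobile} is a one-face map with three kinds of nodes: vertices, of any positive degree, at even sites; midpoints, of degree $2$, at odd sites; and centers, of degree $3$, at odd sites. Each edge joins a midpoint either to a center at the same site or to a vertex at an adjacent site. Sites are considered up to a common even shift.
\end{definition}

The following is the bijection of \cite{BDG} for arbitrary maps, restricted to triangulations. It was extended to all genera in \cite{Ch09}.

\begin{theorem}[\cite{BDG,Ch09}]\label{thm:BDG}
The construction above is a bijection, preserving automorphism groups, between pointed triangulations of genus $g$ and mobiles of genus $g$. Heights are recovered by shifting the smallest occupied site to $1$ or $2$.
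\end{theorem}

The occupied sites form an interval, the \emph{support}. A \emph{bond} is a pair of consecutive sites of the support. The \emph{layer data} of a pointed triangulation consist of the support, the number of nodes of each kind at each site, and the number of links on each bond.

\subsection{A product formula for the layers}

\begin{definition}\label{def:profile}
A \emph{profile} $\sigma$ consists of an interval of at least two sites, up to even shifts, and of the following nonnegative integers.

Each bond carries a pair $(\alpha,\beta)$. For a site $s$, let $A_s$ and $B_s$ be the sums of $\alpha$ and of $\beta$ over the bonds at $s$. Let $\iota_s=0$ at the two end sites and $\iota_s=1$ elsewhere.

An even site carries numbers $\nu_{s,l}$, $l=1,3,5,\dots$, with $\sum_l l\nu_{s,l}=A_s+1$. We put $D_s=A_s+B_s+\iota_s$.

An odd site carries a number $j_s$ such that $f_s=A_s-B_s+3j_s+\iota_s-1$ is nonnegative. We put $E_s=B_s+2f_s$.

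The \emph{weight} of $\sigma$ is
\begin{equation}\label{eq:W}
W(\sigma)=\prod_{\text{bonds}}\frac1{\alpha!\,\beta!}\;
\prod_{s\text{ even}}\frac{D_s!}{\prod_l\nu_{s,l}!\,(l2^{l-1})^{\nu_{s,l}}}\;
\prod_{s\text{ odd}}\frac{E_s!}{f_s!\,j_s!\,12^{j_s}}.
\end{equation}
Its layer data are $\alpha+\beta+1$ links on a bond, $\sum_l\nu_{s,l}$ vertices at an even site, and $E_s+1$ midpoints and $f_s+j_s$ centers at an odd site.
\end{definition}

\begin{theorem}\label{thm:product}
The number of pointed triangulations with given layer data is the sum of $W(\sigma)$ over the profiles with these layer data.
\end{theorem}

Put $g_s=\frac12\sum_l(l-1)\nu_{s,l}$ and $M_s=D_s+1$ at even sites, and $g_s=j_s$ and $M_s=E_s+1$ at odd sites. We call $M_s$ the \emph{size} of $s$. Thus $M_{2i}$ counts the edges between heights $i-1$ and $i$, and $M_{2i+1}$ counts the flat edges of height $i$. Counting triangles, vertices and edges gives the \emph{totals} $(n,g)$ of a profile:
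\begin{equation}\label{eq:totals}
n+1=\sum_{s\text{ even}}(A_s+1)+2\sum_{s\text{ odd}}j_s,\qquad g=\sum_sg_s,\qquad 3n=\sum_sM_s.
\end{equation}

\begin{example}
Let $(n,g)=(2,1)$. On each of the two supports with two sites, the profiles with $1,2,3,4$ links have total weights $1,\frac12,\frac13,\frac14$. There is one more profile, with three sites and weight $\frac12$. The sum is $14/3$, in agreement with $\tau(2,1)=28$.
\end{example}

\section{Loop equations and combinatorics}\label{sec:loop}

\subsection{Boundary conditions}
We build a mobile site by site. The intermediate objects are possibly disconnected maps with free half-edges, called \emph{legs}. A face with $k$ legs is recorded by a variable $p_k$. A face without legs survives all later gluings, so it must not appear before the last one. We therefore set $p_0=0$.

Let $G$ be a series in $p_1,p_2,\dots$ without constant term. Let $\sD_kG$ be the result of gluing the $k$ legs of a new face to distinct legs of $G$ in all possible ways. The operators $\sD_k$ commute. Gluing all the legs of $F$ to legs of $G$ gives $F(\sD)G$, where $p_k$ is replaced by $\sD_k$ in $F$. Finally, let $\langle F,G\rangle$ count the gluings that use all legs of both $F$ and $G$ and produce exactly one face.

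\subsection{Cut-and-join equation}
As in \cite[Section 4]{DOPS}, we treat the legs of the new face one at a time, in cyclic order. At each stage the unused new legs are consecutive on a single face. This face has a mixed boundary condition, since it also carries some number $l$ of old legs. We record it by $x^l$.

The next new leg is glued either to one of these $l$ legs, which cuts the face in two, or to a leg of another face, which joins the two faces. So one step is the operator
\begin{equation}\label{eq:loop}
\sT(x^lG)=\sum_{i=1}^{l-1}p_i\,x^{l-1-i}\,G+\sum_{i\ge1}i\,x^{l+i-1}\frac{\p G}{\p p_i},
\end{equation}
and $\sD_kG$ is obtained from $\sT^kG$ by the substitution $x^l\mapsto p_l$.

\subsection{Specialization of the loop equation}
We put $p_k=a^k-b^k$, with $a=w+\ep/2$ and $b=w-\ep/2$. For $G$ without constant term, the specialization is divisible by $\ep$. We write it as $\ep\,\varphi_G(\ep,w)$.

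\begin{lemma}\label{lem:spec}
For $F,G$ without constant terms,
\[
\varphi_{F(\sD)G}=\p_w\,\varphi_F(\p_w,\p_\ep)\,\varphi_G,\qquad
\langle F,G\rangle=\varphi_F(\p_w,\p_\ep)\,\varphi_G\big|_{\ep=w=0}.
\]
\end{lemma}

\begin{proof}
Let $P=\p_a$ and $Q=-\p_b$. For a series $U$ in $x,p_1,p_2,\dots$, let $U_a$ and $U_b$ be its specializations with $x=a$ and $x=b$. Equation~\eqref{eq:loop} becomes
\[
(\sT U)_a=PU_a-\frac{U_a-U_b}{\ep},\qquad (\sT U)_b=QU_b+\frac{U_a-U_b}{\ep}.
\]
Let $H_k=(P^k-Q^k)/(P-Q)$. We have $P\ep=Q\ep=1$ and $H_{k+1}=PH_k+Q^k=QH_k+P^k$. By induction on $k$,
\[
(\sT^kG)_a=(\ep P^k+H_k)\varphi_G,\qquad(\sT^kG)_b=(\ep Q^k+H_k)\varphi_G.
\]
Subtracting gives $\varphi_{\sD_kG}=(P^k-Q^k)\varphi_G$. Since $P-Q=\p_w$ and $(P+Q)/2=\p_\ep$, the first formula follows.

If $G$ has $k$ legs, then $\sT^{k-1}G=c_1x+c_2p_1$. The last gluing makes two faces from the first term and one face from the second. Hence
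\[
\langle p_k,G\rangle=c_2=Q(\sT^{k-1}G)_a=(P^{k-1}+QH_{k-1})\varphi_G=H_k\varphi_G,
\]
where we used that $\varphi_G$ has degree $k-1$. The second formula now follows from $\langle p_kF,G\rangle=\langle p_k,F(\sD)G\rangle$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:product}}
The nonempty collections of vertices at an even site, marked by $v$, have the series $K=\exp(v\sum_kp_k/k)-1$. Its specialization is $\big(\frac{1-b}{1-a}\big)^v-1$, so
\[
\varphi_K=\frac1\ep\bigg(\exp\Big(v\sum_{l\text{ odd}}\frac{1}{l2^{l-1}}\frac{\ep^l}{(1-w)^l}\Big)-1\bigg).
\]
The midpoints and centers at an odd site, with centers marked by $u$, have the series $K=\exp(u\sD_3/3)(e^{p_2/2}-1)$. Since $p_2=2\ep w$ and $p_3=3\ep w^2+\ep^3/4$, Lemma~\ref{lem:spec} gives
\[
\varphi_K=\exp\Big(u\,\p_\ep^2\p_w+\frac u{12}\p_w^3\Big)\sum_{E\ge0}\frac{\ep^Ew^{E+1}}{(E+1)!}.
\]
Write $K(k,h)=\p_\ep^k\p_w^h\varphi_K|_{\ep=w=0}$. In the two cases we get, respectively,
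\[
K(k,h)=(k+h)!\sum_{\sum l\nu_l=k+1}\ \prod_l\frac{v^{\nu_l}}{\nu_l!\,(l2^{l-1})^{\nu_l}},
\]
\[
K(k,h)=\sum_{f-3j=h-k-1}\frac{(k+2f)!\,u^{f+j}}{f!\,j!\,12^j}.
\]

Use separate markers at each site. Let $F_s$ count the part of the mobile at sites up to $s$, with the links to $s+1$ cut. Then $F_s=K_s$ at the first site and $F_s=F_{s-1}(\sD)K_s$ at interior sites. The number of mobiles is $\langle F_{s-1},K_s\rangle$, where $s$ is the last site.

A monomial $\ep^qw^p$ of $\varphi_{F_{s-1}}$ corresponds to $p+q+1$ links. By Lemma~\ref{lem:spec}, at an interior site it produces
\[
\sum_{p',q'}K_s(p+q',\,q+p'+1)\,\frac{\ep^{q'}w^{p'}}{q'!\,p'!},
\]
and at the last site it produces $K_s(p,q)$. On each bond, let $\alpha$ be the one of $p,q$ that enters the first argument of $K$ at the even site, and let $\beta$ be the other. An even site then contributes $K_s(A_s,B_s+\iota_s)$, an odd site contributes $K_s(B_s,A_s+\iota_s)$, and a bond contributes $1/(\alpha!\beta!)$. This is \eqref{eq:W}. \qed

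\section{The shape of a profile}\label{sec:shape}

\subsection{Regular profiles}
To each vertex $o$ of $T_{n,g}$ we attach a random profile with the layer data of $(T_{n,g},o)$, chosen proportionally to $W$. By Theorem~\ref{thm:product}, the profile of a uniform vertex has the law $W/Z(n,g)$.

A \emph{change} of a profile alters one of the numbers $\alpha,\beta,j_s,\nu_{s,l}$ by any amount, or adds or removes an end site.

\begin{definition}
A profile $\sigma$ with totals $(n,g)$ is \emph{regular} if:
\begin{enumerate}
\item[(R1)] on one of the two sides of each bond there are at most $C(\alpha+\beta+1)\log n$ links and centers;
\item[(R2)] $W(\sigma)\ge\exp(-n^{2/3})Z(n,g)$;
\item[(R3)] $W(\sigma')\le\exp(\log^2n)W(\sigma)$ for each profile $\sigma'$ with the same totals that is within $30$ changes of $\sigma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
With high probability the profiles of all vertices are regular.
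\end{lemma}

\begin{proof}
No triangle to the left of a bond shares an edge with a triangle to its right. So the triangles on either side are bounded by at most $3(\alpha+\beta+1)$ edges, and Theorem~\ref{thm:BCL} gives (R1) for all vertices at once.

Under (R1) there are $O(\log^2n)$ sites, and hence $\exp O(\sqrt n\log^2n)$ profiles. Those violating (R2) thus have probability $o(1/n)$. A given $\sigma'$ is within $30$ changes of $n^{O(1)}$ profiles with totals $(n,g)$, so (R3) fails with probability at most $n^{O(1)}\exp(-\log^2n)$. A union bound over the vertices completes the proof.
\end{proof}

The rest of this section is deterministic.

\subsection{Balance equations}
We use four moves. In the table, $D$ and $\nu_l$ refer to the even end of a bond, and $E,f,j$ to its odd end. The ratio of the new weight to the old one is given up to bounded shifts of the individual factors.
\[
\renewcommand{\arraystretch}{1.4}
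\begin{array}{c|l|c|c}
&\text{move}&\text{ratio}&\text{change of }(n,g)\\\hline
\mathrm{I}&\beta+1&Df/(\beta E)&(0,0)\\
\mathrm{II}&\alpha+1,\ \nu_1+1&DE^2/(\alpha f\nu_1)&(1,0)\\
\mathrm{III}&j+1&E^6/(12jf^3)&(2,1)\\
\mathrm{IV}&\nu_l+1,\ \nu_{l-2}-1,\ \nu_1-2&(l-2)\nu_{l-2}\nu_1^2/(4l\nu_l)&(0,1)
\end{array}
\]
We can also add an end site at the cost of a factor $n^{O(1)}$. A new even site gets $\alpha=\beta=0$ and $\nu_1=1$. A new odd site gets $\alpha=1$ and $\beta=j=0$, and $\nu_1$ grows by one at its neighbour.

Let $\hl\asymp1$, $\hN\asymp n$ and $\Delta\ge\log^2n$. For a profile $\sigma'$ with totals $(n',g')$, put $\hat W(\sigma')=W(\sigma')\hl^{n'}\hN^{-2g'}$. We say that $\sigma$ is \emph{$(\hl,\hN,\Delta)$-balanced} if
\begin{equation}\label{eq:bal}
\hat W(\sigma')\le\hat W(\sigma)\exp(\Delta+Ct^2/n)
\end{equation}
whenever $\sigma'$ is within $20$ changes of $\sigma$ and all variables and totals differ by at most $t\le cn$.

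\begin{lemma}\label{lem:bal}
Let $\sigma$ be balanced, and let $s$ have size $M\ge C\Delta$. Then both neighbours of $s$ lie in the support and have sizes $\asymp M$. For each of the two bonds at $s$ we have $\alpha,\beta,f,\nu_1\asymp M$ and, with errors $O(\sqrt{\Delta M})$,
\begin{equation}\label{eq:four}
\beta=\frac{Df}{E},\quad \alpha=\frac{\hl DE^2}{f\nu_1},\quad
j=\frac{\hl^2E^6}{12\hN^2f^3},\quad
\nu_l=\frac{l-2}{l}\Big(\frac{\nu_1}{2\hN}\Big)^2\nu_{l-2}.
\end{equation}
\end{lemma}

\begin{proof}
All variables at a site or on its bonds are at most its size. Suppose that a neighbour of $s$ is absent or has size at most $t=\lceil\epsilon M\rceil$, and add it if it is absent. If $s$ is even, apply II followed by I, $t$ times. If $s$ is odd, apply II $t$ times. In both cases $W$ is multiplied by at least
\[
\frac{M^{2t}\,t!}{(2t)^{2t}(2M)^t}\ge(c/\epsilon)^t.
\]
This contradicts \eqref{eq:bal} if $\epsilon$ is a small constant. So the neighbours have size at least $cM$. The same statement applied to a larger neighbour shows that they have size at most $CM$.

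Now take $t=\lceil\sqrt{\Delta M}\rceil$ and divide all variables by $M$. The ratio of $\hat W$ under a move has the form $U/V$, where $U,V$ are monomials in the rescaled variables with bounded coefficients; we include the factor $(M/\hN)^2$ in $U$. If the move can be made $t$ times, then \eqref{eq:bal} gives $U\le V+O(t/M)$. If it cannot, then a variable occurring in $U$ is $O(t/M)$, and the same bound holds. The inverse move gives the opposite bound. Hence $U=V+O(t/M)$.

For II this forces $\alpha,f,\nu_1\asymp M$, and then for I it forces $\beta\asymp M$. Dividing by these variables gives \eqref{eq:four}.
\end{proof}

\begin{lemma}\label{lem:anchor}
A regular profile has an even site of size at least $c_0n$, for a constant $c_0>0$. Call the leftmost such site the \emph{anchor}, and put
\[
\hl=\frac{\alpha f\nu_1}{DE^2},\qquad \hN^2=\frac{\nu_1^3}{12\nu_3},
\]
using the bond to its right. Then $\hl=\lambda+o(1)$ and $\hN=N+o(n)$, and the profile is $(\hl,\hN,\log^2n)$-balanced.
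\end{lemma}

\begin{proof}
In \eqref{eq:W}, assign each $\beta!$ to the even end of its bond and each $\alpha!$ to the odd end. At a site $s$, the argument of the factorial in the numerator then exceeds the sum of those in the denominator by $2g_s+\iota_s-1$. By the multinomial theorem, the factor of $s$ is at most $4^{M_s}M_s^{2g_s}$. Thus $W(\sigma)\le4^{3n}(\max M_s)^{2g}$. By (R2) and Theorem~\ref{thm:BL}, $W(\sigma)\ge e^{-Cn}n^{2g}$. Therefore $\max M_s\ge cn$.

Any profile with totals $(n',g')$ has weight at most $Z(n',g')$. So (R2), Theorem~\ref{thm:BL} and \eqref{eq:dPsi} show that $\sigma$ is $(\lambda,N,o(n))$-balanced. Lemma~\ref{lem:bal} now gives the anchor. It also shows that $\alpha,f,\nu_1,\nu_3\asymp n$ there, and that $\hl=\lambda+o(1)$ and $\hN=N+o(n)$.

Let $\sigma'$ be as in \eqref{eq:bal}. We \emph{restore} its totals to $(n,g)$ by $O(t)$ applications, at the anchor, of II, of IV with $l=3$, and of their inverses. This multiplies $\hat W$ by $\exp O(t^2/n)$. Now apply (R3).
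\end{proof}

From now on $\sigma$ is regular, and we shift its anchor to the site $0$. Put $\eta=\hl/\hN$. At sites of size at least $C\log^2n$, define
\[
(y_s,z_s)=\begin{cases}(\hl D_s/\nu_{s,1},\ D_s),&s\text{ even},\\(f_s/E_s,\ E_s^2/f_s),&s\text{ odd},\end{cases}
\]
\[
X_s=y_s+\frac{\eta z_s}2,\qquad Y_s=y_s-\frac{\eta z_s}2.
\]
Thus $y_s\asymp1$ and $z_s\asymp M_s$, and $X_s,Y_s$ are bounded. Let
\[
\Theta_s(X)=1-\hl/X\quad(s\text{ even}),\qquad \Theta_s(X)=X-X^2\quad(s\text{ odd}),
\]
and write $\Theta_s[X,Y]$ for the divided difference.

\begin{lemma}\label{lem:approx}
Fix $a>0$, and suppose that $M_s\ge n^a$. Then
\begin{equation}\label{eq:approx}
\begin{aligned}
Y_{s-1}+Y_{s+1}&=\Theta_s(Y_s)+O(M_s^{-1/3}),\\
z_{s-1}+z_{s+1}&=\big(\Theta_s[X_s,Y_s]+O(M_s^{-1/3})\big)z_s.
\end{aligned}
\end{equation}
If $s$ is even, then $Y_s\ge c$, and the number of vertices at $s$ is $\hN\log(X_s/Y_s)+O(M_s^{2/3})$.
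\end{lemma}

\begin{proof}
In this proof, $\approx$ allows an error $O(M_s^{2/3})$. Let $s$ be even, and put $\zeta=\nu_1/(2\hN)=\eta z_s/(2y_s)$. By \eqref{eq:four}, $l\nu_l=2\hN\zeta^l+o(n)$ for each fixed odd $l$. Since $\sum l\nu_l\le3n$, we get $\zeta\le1-c$, and so $Y_s\ge c$.

Next, $\nu_l=0$ for $l>\log^3n$. Otherwise take $t=\lfloor\frac12\log^3n\rfloor$, decrease $\nu_l$ by $1$, increase $\nu_{l-2t}$ by $1$, and increase $\nu_1$ by $2t$. This multiplies $\hat W$ by at least $n^{-C}(\zeta+o(1))^{-2t}$, contrary to \eqref{eq:bal}. We may therefore iterate the last relation of \eqref{eq:four} and sum over $l\le\log^3n$:
\[
A_s\approx\frac{\nu_1}{1-\zeta^2}=\frac{\hl\,y_sz_s}{X_sY_s},\qquad
\sum_l\nu_l\approx\hN\log\frac{1+\zeta}{1-\zeta}=\hN\log\frac{X_s}{Y_s}.
\]
Also $B_s\approx z_s-A_s$. If $s$ is odd, then $j_s\approx\eta^2z_s^3/12$ by \eqref{eq:four}, so
\[
B_s=E_s-2f_s=y_sz_s(1-2y_s),
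\]
\[
A_s=E_s-f_s-3j_s\approx z_s\Big(y_s-y_s^2-\frac{\eta^2z_s^2}4\Big).
\]

On the other hand, \eqref{eq:four} says that $\alpha\approx y_{\rm even}z_{\rm odd}$ and $\beta\approx z_{\rm even}y_{\rm odd}$ on each bond. Summing over the two bonds at $s$ gives second expressions for $A_s$ and $B_s$. For both parities, comparing them yields the second line of \eqref{eq:approx} and
\[
y_{s-1}+y_{s+1}=\tfrac12\big(\Theta_s(X_s)+\Theta_s(Y_s)\big)+O(M_s^{-1/3}).
\]
Subtracting $\eta/2$ times the second line gives the first.
\end{proof}

\subsection{The exact recursion}
In this subsection $\hl=\lambda$ corresponds to an arbitrary $L>0$. Consider
\begin{equation}\label{eq:rec}
X_{s-1}+X_{s+1}=\Theta_s(X_s),\qquad s\in\mathbb Z.
\end{equation}
Put $r=m/(1+10m+m^2)$ and $\omega=\lambda/r$. There is a solution $Y^*$ equal to $r$ at even sites and to $(1-\omega)/2$ at odd sites. The derivatives $\Theta_s'=\Theta_s'(Y_s^*)$ are $\omega/r$ and $\omega$, and their product is $(\mu+\mu^{-1})^2$. For a sequence $z$, write $\tilde z_s=\sqrt{\Theta'_s}\,z_s$. The linearization of \eqref{eq:rec} at $Y^*$ is then
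\begin{equation}\label{eq:lin}
\tilde z_{s-1}+\tilde z_{s+1}=(\mu+\mu^{-1})\tilde z_s.
\end{equation}

For $\xi>0$ let $q_i=\xi m^i/(1+\xi m^i)$ and
\begin{equation}\label{eq:sol}
\delta_{2i}=\kappa^2q_i(1-q_i),\qquad\delta_{2i+1}=\kappa(q_i-q_{i+1}).
\end{equation}
Substitution shows that $Y^*+\delta$ solves \eqref{eq:rec}, and that
\begin{equation}\label{eq:tele}
1+\frac{\delta_{2i}}r=\frac{(1+\xi m^{i-1})(1+\xi m^{i+1})}{(1+\xi m^i)^2}.
\end{equation}
With negative $\xi$, these are the formulas for the planar two-point function, see \cite{BG}. We have
\begin{equation}\label{eq:sums}
\sum_{s\text{ even}}\log\Big(1+\frac{\delta_s}r\Big)=L,\qquad
\sum_{s\text{ even}}\delta_s+\sum_{s\text{ odd}}\Big(Y_s^*\delta_s+\frac{\delta_s^2}2\Big)=\frac\kappa2.
\end{equation}
The first sum telescopes. For the second, sum $\delta_{s-1}+\delta_{s+1}=\omega\delta_s-\delta_s^2$ over odd $s$ and use $\sum_{s\text{ odd}}\delta_s=\kappa$.

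\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item Let $Y$ be a bounded solution of \eqref{eq:rec} with $Y_s\ge c$ at even sites. Suppose that $z_{s-1}+z_{s+1}=\Theta_s[X_s,Y_s]z_s$ for a positive sequence $z$ and a bounded sequence $X\ge Y$. Then $Y=Y^*$.
\item If $Y^*+\delta$ solves \eqref{eq:rec} and $\delta$ is positive and summable, then $\delta$ has the form \eqref{eq:sol}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At odd sites $Y_s-Y_s^2>0$, so $Y_s>0$. Let $u$ and $v$ be the infima of $Y$ over even and odd sites. Then $v<1/2$, $u\ge\lambda/(1-2v)$ and $v-v^2\ge2u$. Hence $v(1-v)(1-2v)\ge2\lambda$. The smallest positive solution of this inequality is $(1-\omega)/2$, because $\omega>1/\sqrt3$. It follows that $V=Y-Y^*\ge0$.

We have $V_{s-1}+V_{s+1}=\Theta_s[Y_s,Y_s^*]V_s$. So if $V\ne0$, then $V$ is positive everywhere. Put $\Omega_s=V_{s+1}z_s-V_sz_{s+1}$. By strict concavity of $\Theta_s$,
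\[
\Omega_s-\Omega_{s-1}=\big(\Theta_s[Y_s,Y_s^*]-\Theta_s[X_s,Y_s]\big)z_sV_s\ge cz_sV_s^2>0.
\]
After a reflection if necessary, $\Omega_s$ is at least a positive constant for all large $s$. There $V/z$ increases, so $z$ and $\Omega$ are bounded above. Since $V_{s+1}z_s\ge\Omega_s$, both $V$ and $z$ are bounded away from zero there. The last display then gives $\Omega_s\to\infty$, a contradiction.

(2) Two steps of \eqref{eq:rec} define a map of the plane. By \eqref{eq:lin}, $Y^*$ is a hyperbolic fixed point, with eigenvalues $m^{\pm1}$. Its local stable manifold is a curve, which \eqref{eq:sol} parametrizes for small real $\xi$. So $\delta$ agrees with \eqref{eq:sol} for large $s$, with $\xi>0$ by positivity. The recursion determines the other values.
\end{proof}

\subsection{Sizes of the layers}
Fix $0<a\le1/10$, and let $s_1$ be an odd integer nearest to $2(1-3a)\ell$. We call the bonds $\pm\{s_1,s_1+1\}$ the \emph{cuts}. Put $\varrho=\mu(1-\omega)/(2\sqrt r)$.

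\begin{proposition}\label{prop:shape}
For a regular profile the following hold.
\begin{enumerate}
\item $\hl=\lambda+O(n^{-\gamma})$, with $\gamma>0$ independent of $a$.
\item $M_s\asymp n\mu^{|s|}$ for $|s|\le s_1+1$, and there are $O(n^{3a}\log n)$ triangles beyond the cuts.
\item On the cuts, $\alpha\asymp n^{3a}$ and $\beta/\alpha=\varrho+O(n^{-c})$.
\item For some $\xi\asymp1$, the numbers of vertices at the even sites are $N\log(1+\delta_s/r)$, with $\delta$ as in \eqref{eq:sol} and with total error $o(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat L,\hmu,\hat\kappa$ correspond to $\hl$. In this proof $Y^*$, $\Theta_s'$ and \eqref{eq:sol} are also taken at $\hl$.

\emph{Step 1: $Y$ is close to $Y^*$.} Take any sequence of regular profiles and of sites $s$ with $M_s\ge n^a$. By Lemmas~\ref{lem:bal} and~\ref{lem:approx}, along a subsequence the sequences $(X_{s+i},Y_{s+i},z_{s+i}/z_s)_{i\in\mathbb Z}$ converge pointwise to a triple as in Lemma~\ref{lem:rigid}(1). Hence $V=Y-Y^*$ is $o(1)$, uniformly on such sites. Since $\hmu+\hmu^{-1}\ge2+c$, equation \eqref{eq:approx} now gives
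\[
|\tilde V_s|\le(1-c)\max(|\tilde V_{s-1}|,|\tilde V_{s+1}|)+O(n^{-a/3})\qquad\text{if }M_s\ge n^a.
\]
Let $I$ be the maximal interval around $0$ on which $\tilde z_s\ge n^{2a}$. Neighbouring sizes are comparable, so starting from $s\in I$ we can iterate this inequality $c\log n$ times. Thus $V_s=O(n^{-c})$ on $I$. For $\delta'=\eta z$ we obtain
\begin{equation}\label{eq:dprime}
\delta'_{s-1}+\delta'_{s+1}=\Theta_s(Y_s^*+\delta_s')-\Theta_s(Y_s^*)+O(n^{-c}\delta_s'),\qquad s\in I.
\end{equation}
Moreover, up to $O(n^{-c})$, the quantity $\eta M_s$ equals $\delta'_s$ at even sites and $Y_s^*\delta_s'+(\delta_s')^2/2$ at odd sites.

\emph{Step 2: almost all edges are near the anchor.} Any pointwise subsequential limit of $\delta'$ is positive, and it is summable because $\sum M_s=3n$. By Lemma~\ref{lem:rigid}(2) it has the form \eqref{eq:sol}. By \eqref{eq:sums}, the limits of $\eta M_s$ add up to the limit of $\kappa/2$. By Lemma~\ref{lem:anchor}, this is also the limit of $3n\eta=\sum\eta M_s$. So no mass is lost: for each $\epsilon>0$ there is $s_0$ such that $\sum_{|s|\ge s_0}M_s\le\epsilon n$ for all regular profiles with $n$ large.

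\emph{Step 3: decay.} We treat $s>0$; the other side is the same. Let $\rho_s=\tilde z_{s+1}/\tilde z_s$. For $s\in I$ with $s\ge s_0$ and $\epsilon$ small,
\[
\rho_{s-1}^{-1}+\rho_s=\hmu+\hmu^{-1}+O(M_s/n+n^{-c})\ge2+c.
\]
If $\rho_s\ge1$ for such an $s$, then $s+1\in I$ and $\rho_{s+1}\ge1$, and so on forever. This is impossible. So $\rho_s<1$, and hence $\rho_{s-1}\le1/(1+c)$. In particular, the right end $s_+$ of $I$ is $O(\log n)$.

The same equation gives $|\rho_{s-1}-\hmu|\le\hmu|\rho_s-\hmu|+O(M_s/n+n^{-c})$. Therefore
\begin{equation}\label{eq:rho}
|\rho_s-\hmu|\le C\big(M_s/n+n^{-c}+\hmu^{s_+-s}\big).
\end{equation}
These errors have a bounded sum, so $M_s\asymp n\hmu^{|s|}$ on $I$. Since $\hmu=\mu+o(1)$, we get $s_+-s_1\ge c\log n$ and $M_{s_1}=n^{3a+o(1)}$. By (R1), there are $O(M_{s_1}\log n)$ triangles beyond the cuts.

\emph{Step 4: the value of $\hl$.} Choose $\xi\asymp1$ in \eqref{eq:sol} so that $\delta_{s_1}=\delta'_{s_1}$, and put $u=\delta'-\delta$. By \eqref{eq:rho}, $u_{s_1+1}=O(n^{-c}\hmu^{s_1})$. By \eqref{eq:dprime},
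\[
\tilde u_{s-1}+\tilde u_{s+1}=\big(\hmu+\hmu^{-1}+O(\hmu^{|s|})\big)\tilde u_s+O(n^{-c}\hmu^{|s|}).
\]
The perturbation of the coefficient is summable, so a product of $k$ consecutive transfer matrices has norm $O(\hmu^{-k})$. Solving backwards from $s_1$ gives $|u_s|\le Cn^{-c}\hmu^s\log n$ for $|s|\le s_1$. We also have $|u_s|\le C\hmu^{|s|}$. Together these give $\sum_{|s|\le s_1}|u_s|=O(n^{-c})$, with a smaller $c$.

We can now count vertices and edges by Lemma~\ref{lem:approx} and \eqref{eq:sums}:
\[
n-2g=\hN\hat L+O(n^{1-c}),\qquad 3n=\frac{\hN\hat\kappa}{2\hl}+O(n^{1-c}).
\]
Comparing the quotient with \eqref{eq:L}, we find $\hat L=L+O(n^{-c})$. Since $\hl$ does not depend on $a$, the choice $a=1/10$ proves (1).

We may now drop the hats in Steps 3 and 4, which gives (2) and (4). On the right cut, $\beta/\alpha=z_{s_1+1}y_{s_1}/(y_{s_1+1}z_{s_1})+O(n^{-c})$. So (3) follows from Step 1 and \eqref{eq:rho}.
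\end{proof}

\section{The ends of a profile}\label{sec:ends}

An \emph{end} of a regular profile is the part beyond one of the cuts. It begins with an even site. We call it \emph{planar} if $g_s=0$ at all its sites.

We shall modify the ends and restore the totals at the anchor, as in Lemma~\ref{lem:anchor}. The old anchor keeps a size of at least $c_0n/2$. So, given the modified profile, there are only $O(1)$ possibilities for its position.

\subsection{Planarity}

\begin{lemma}\label{lem:planar}
If $a$ is small enough, the regular profiles with a non-planar end have probability $o(1/n)$.
\end{lemma}

\begin{proof}
In an end, the number of sites and all variables are $O(n^{4a})$. If $\nu_l>0$ for some $l\ge3$, apply the inverse of IV. If $j>0$ at some site, apply II three times on the bond to its inner neighbour, which is not a cut, and then apply the inverse of III.

In either case $g$ drops by one, $n$ changes by $O(1)$, and $W$ changes by a factor $n^{O(a)}$. Restoring the totals multiplies $W$ by a factor $\asymp\hN^2$. We obtain $\sigma'$ with $W(\sigma')\ge n^{2-O(a)}W(\sigma)$, and each $\sigma'$ arises from $n^{O(a)}$ profiles $\sigma$. The probability in question is thus at most $n^{-2+O(a)}$.
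\end{proof}

We fix such an $a$, with also $4a<\min(\gamma,1/2)$. A profile is \emph{good} if it is regular and both its ends are planar. With high probability the profiles of all vertices are good.

\subsection{Planar ends as a branching walk}
Fix $(\alpha,\beta)$ on a cut, as in Proposition~\ref{prop:shape}(3). For a planar end $F$ that can be attached to this cut, let $|F|$ be its number of vertices. Let $\mathbb Q(F)$ be the probability proportional to $\lambda^{|F|}$ times the factors of \eqref{eq:W} that belong to $F$.

\begin{lemma}\label{lem:Q}
The law $\mathbb Q$ is well defined, and $\mathbb Q(|F|\le n^{4a})\to1$. For $k\le10\ell$,
\begin{align*}
\mathbb Q(F\text{ has more than }k\text{ sites})&\le C\alpha\mu^k,\\
\mathbb Q(F\text{ has at most }k\text{ sites})&\le C\exp(-c\alpha\mu^k).
\end{align*}
\end{lemma}

\begin{proof}
\emph{Generating functions.} Let $\psi(w)=\lambda/(1-w)$ at even sites and $\psi(w)=\frac12(1-\sqrt{1-4w})$ at odd sites. These invert the functions $\Theta_s$, taken at $\lambda$. For both parities, the planar part of the site factor, with weight $\lambda$ per vertex, is
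\[
K^0(k,h)=\p_w^h\,\frac{\psi(w)^{k+1}}{k+1}\Big|_{w=0}.
\]
Let $S_k(p,q)$ be the total weight of the planar continuations, with at most $k$ sites, of a bond carrying $(p,q)$ in the notation of Section~\ref{sec:loop}. On a cut, $(p,q)=(\alpha,\beta)$. A bar will indicate the opposite parity. Then $S_0=0$ and
\[
S_k(p,q)=K^0(p,q)+\sum_{p',q'}K^0(p+q',q+p'+1)\frac{\bar S_{k-1}(p',q')}{p'!\,q'!}.
\]
Define series in $w$ and $\lambda$ by $\phi_0=0$ and $\phi_k=\psi(w+\bar\phi_{k-1}(\phi_k))$. Lagrange's formula gives
\[
\frac{\phi_k^{p+1}}{p+1}=\frac{\psi^{p+1}}{p+1}+\sum_{p'\ge0}\frac1{p'!}\,\p_w^{p'}\Big(\psi^p\psi'\,\frac{\bar\phi_{k-1}(\psi)^{p'+1}}{p'+1}\Big).
\]
Expanding the last factor in powers of $\psi$, we find by induction that
\begin{equation}\label{eq:S}
S_k(p,q)=\p_w^q\,\frac{\phi_k(w)^{p+1}}{p+1}\Big|_{w=0}.
\end{equation}

\emph{The walk.} Let a particle at $s$ have offspring generating function $u\mapsto\psi(2Y_{s+1}^*u)/Y_s^*$, and let each child step to $s\pm1$ with equal probabilities. The mean offspring is $2Y^*_{s+1}/(Y_s^*\Theta_s')$. The product of the two means is $4/(\mu+\mu^{-1})^2<1$, and the offspring laws have exponential moments. So the total progeny has an exponential tail.

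Start one particle at $s_1+1$, freeze the particles that reach $s_1$, and let $J$ be their number. The series $\phi_k$ counts the family trees of this walk that stay at sites up to $s_1+k$. Here $w$ marks the frozen particles and $\lambda$ marks the particles at even sites. Take $\alpha+1$ independent walks and condition them on $\sum J=\beta$. By \eqref{eq:S}, the number of sites they visit beyond $s_1$ and their number of particles at even sites have the same joint law as the number of sites of $F$ and $|F|$ under $\mathbb Q$.

The expected number of particles frozen at a given site, as a function of the starting site $s$ and multiplied by $Y^*_s$, solves \eqref{eq:lin}. The bounded solution gives $\mathbb EJ=\varrho$.

Now freeze particles at $s_1+k+1$ as well, and let $J'$ be their number there. In the same way $\mathbb EJ'\asymp\mu^k$, and the mean of $J'$ from the starting site $s_1+i$ is $O(\mu^{k-i})$. The mean number of particles visiting $s_1+i$ is $O(\mu^i)$. Decomposing pairs at their last common ancestor, we get
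\[
\mathbb E(J')^2\le\mathbb EJ'+C\sum_{i\le k}\mu^i\mu^{2(k-i)}\le C\mu^k.
\]
The first and second moment bounds together give
\begin{equation}\label{eq:hit}
\PP(\text{one walk reaches }s_1+k+1)\asymp\mu^k.
\end{equation}

\emph{The conditioning.} Tilt each walk by $u^J$ so that the mean of $J$ becomes $\beta/(\alpha+1)$. This leaves the conditional law unchanged. By Proposition~\ref{prop:shape}(3), $u=1+O(n^{-c})$. Since $J$ has an exponential tail, \eqref{eq:hit} remains true after the tilt for $k\le10\ell$.

The variable $J$ takes the values $0$ and $1$ with positive probability, so the local limit theorem applies uniformly. The event $\sum J=\beta$ has probability at least $c/\sqrt\alpha$, and the sum over half of the walks takes any given value with probability at most $C/\sqrt\alpha$. Hence the conditional law of either half is at most $C$ times its unconditioned tilted law. The three claims follow from Markov's inequality, a union bound and independence, respectively.
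\end{proof}

\subsection{Lengths of the ends}
Let $[-R_-,R_+]$ be the support of a good profile.

\begin{proposition}\label{prop:ends}
For the profile of a uniform vertex and for $k,k'\le10\ell$,
\begin{align*}
\PP(\text{good},\ R_-\ge k,\ R_+\ge k')&\le C\min(1,n\mu^k)\min(1,n\mu^{k'}),\\
\PP(\text{good},\ R_\pm\le k)&\le C\exp(-cn\mu^k).
\end{align*}
\end{proposition}

\begin{proof}
Fix the values on both cuts. Now let $F$ denote the pair of ends, and $\mathbb Q$ the product of the two laws. Let $\sigma$ be good with ends $F$, and let $F'$ be a pair of planar ends with at most $n^{4a}$ vertices each. Replace $F$ by $F'$ and restore the totals, to get $\sigma'$.

By \eqref{eq:totals}, the restoration takes $|F|-|F'|=O(n^{4a})$ moves II. By Proposition~\ref{prop:shape}(1) and the choice of $a$, it multiplies the weight by $(1+o(1))\lambda^{|F'|-|F|}$. Hence
\[
W(\sigma)\,\mathbb Q(F')\le2\,W(\sigma')\,\mathbb Q(F).
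\]
Each pair $(\sigma',F)$ arises $O(1)$ times, even as the values on the cuts vary. Sum over $F'$, and over the good $\sigma$ whose ends lie in a given set $\mathcal A$. We get $\PP(\text{good},F\in\mathcal A)\le C\sup\mathbb Q(\mathcal A)$, where the supremum is over the admissible values on the cuts. It remains to apply Lemma~\ref{lem:Q}, with $\alpha\asymp n\mu^{s_1}$.
\end{proof}

\section{Distances and diameter}\label{sec:dist}

We now prove Theorem~\ref{thm:main}. We work on the event that all profiles are good. Let $H(o)$ be the distance from $o$ to the vertices at the anchor of its profile. By Theorem~\ref{thm:BDG},
\begin{equation}\label{eq:H}
H(o)=\tfrac12R_-+O(1),\qquad\ecc(o)=\tfrac12(R_-+R_+)+O(1).
\end{equation}
Note that $n\mu^{2\ell}=1$.

\subsection{Typical vertices}
Part (3) follows from Proposition~\ref{prop:shape}(4) and \eqref{eq:tele}, since $NL=n-2g$. The same proposition shows that, for every $o$, the proportion of vertices $y$ with $|d(o,y)-H(o)|>t$ is at most $Cm^t+o(1)$. By Proposition~\ref{prop:ends}, the variables $R_\pm-2\ell$ are tight for a uniform vertex. With \eqref{eq:H}, this proves part (1).

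\subsection{The upper bound for the diameter}
Let $t=2L^{-1}\log\log n$. We sum the first bound of Proposition~\ref{prop:ends} over the $O(\log n)$ ways to split $6\ell+2t$ into $k+k'$:
\[
\PP(\text{good},\ R_-+R_+\ge6\ell+2t)\le Cn^2\mu^{6\ell+2t}\log n=\frac{C}{n\log n}.
\]
By a union bound over the vertices, $\diam T_{n,g}\le3\ell+t+O(1)$ with high probability. The second bound of Proposition~\ref{prop:ends} shows in the same way that, with high probability,
\begin{equation}\label{eq:low}
R_\pm\ge2\ell-2t\qquad\text{for every vertex.}
\end{equation}

\subsection{The lower bound for the diameter}
Let $h=\lfloor\ell-6L^{-1}\log\log n\rfloor$. Let $\mathcal P_k$ be the set of rooted planar triangulations with $2k$ triangles whose root edge is not a loop and which have a vertex at distance at least $h$ from both ends of the root. We first show that, for some $k=O(\log n)$,
\begin{equation}\label{eq:Pk}
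|\mathcal P_k|\,\lambda^k\ge\frac{c\,m^h}{\log^2n},\qquad \tau(n+k,g)\le C\lambda^{-k}\tau(n,g).
\end{equation}

Take a planar mobile rooted at a corner of a vertex, with weight $\lambda$ per vertex. Contract each cluster of midpoints and centers to one particle. This gives the branching walk of Lemma~\ref{lem:Q}, without freezing, up to the normalizing factor $r$. By \eqref{eq:hit}, symmetry and the exponential tail of the progeny, with probability at least $cm^h$ this walk goes $2h$ sites to the left and has at most $C\log n$ particles. By Theorem~\ref{thm:BDG}, such a mobile encodes an element of some $\mathcal P_k$, rooted at a descending edge, together with one of its $k+2$ vertices. The first inequality follows by the pigeonhole principle.

For the second, take the regular profiles with totals $(n+k,g)$. They carry almost all of $Z(n+k,g)$. Apply the inverse of II at the anchor $k$ times. By Proposition~\ref{prop:shape}(1), this multiplies the weight by $(1+o(1))\lambda^k$, and each resulting profile arises $O(1)$ times. This proves \eqref{eq:Pk}.

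A \emph{tentacle} is a set of $2k$ triangles glued as in an element of $\mathcal P_k$ slit open along its root edge. Let $\pi$ be the probability that $T_{n,g}$ has no tentacle. Take a rooted triangulation without tentacles, slit its root edge, and glue in a slit element of $\mathcal P_k$. This gives $\pi\tau(n,g)|\mathcal P_k|$ triangulations of genus $g$ with $2(n+k)$ triangles and a distinguished tentacle.

Two tentacles that can be distinguished in this way in the same triangulation must share a triangle, since otherwise the removal of one would leave the other. A tentacle containing a given triangle can be explored from that triangle across sides, in a fixed order. It is determined by the two steps, out of at most $6k$, at which a boundary side is met. So each triangulation is obtained $O(k^3)$ times, and
\[
\pi\,\tau(n,g)\,|\mathcal P_k|\le Ck^3\,\frac{\tau(n+k,g)}{6(n+k)}.
\]
By \eqref{eq:Pk}, $\pi\le C\log^5n/(nm^h)\le C/\log n$.

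So with high probability there is a tentacle. Let $o$ be a vertex in it at distance at least $h$ from its boundary, and let $o'$ be a boundary vertex. The boundary vertices are equal or adjacent, so $d(o,y)\ge h+d(o',y)-1$ for all $y$ outside the tentacle. Most vertices $y$ satisfy both $|d(o,y)-H(o)|\le C$ and $|d(o',y)-H(o')|\le C$. Therefore $H(o)\ge h+H(o')-C$. By \eqref{eq:H} and \eqref{eq:low},
\[
\ecc(o)\ge h+2(\ell-t)-C=3\ell-O(\log\log n).
\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{remark}
We expect $\diam T_{n,g}-3\ell$ to be tight as well, but we do not prove it. The term $\log\log n$ comes from the union bounds of this section.
\end{remark}

\end{document}
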